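\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textheight=630pt,textwidth=468pt,centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\left\langle#1\right\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\err}{err}

\begin{document}

\title{Optimal Tomography of Tensor Network States\\ via Successive Randomized Thresholding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many copies of an unknown matrix product state are needed to learn it. For $n$ sites, the best known bound for a polynomial time algorithm that handles all such states is cubic in $n$, while the known lower bound is linear. We close this gap. For local dimension $d$ and bond dimension $r$, we show that $O(ndr^2/\varepsilon)$ copies suffice to find, in polynomial time and with constant success probability, a matrix product state of the same bond dimension with infidelity at most $\varepsilon$. There are no logarithmic factors and no assumptions on the Schmidt coefficients. The algorithm is a quantum version of the successive truncations used in low rank tensor recovery, and it reuses one batch of copies at all sites. It applies to every tree tensor network, with a number of copies proportional to the number of degrees of freedom, and it returns a quasi-optimal approximation when the input is an arbitrary mixed state. Finally, we prove lower bounds that match up to universal constants for the tensor train, hierarchical Tucker and Tucker formats.
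\end{abstract}

\section{Introduction and Motivation}

The goal of quantum state tomography is to compute a classical description of an unknown state from measurements on $N$ copies of it. For a unit vector $\psi\in\C^M$, one asks for a unit vector $\phi$ whose infidelity $1-|\ip{\phi,\psi}|^2$ is at most $\varepsilon$. This takes $\Theta(M/\varepsilon)$ copies \cite{Hayashi,Harrow}. For $n$ sites of dimension $d$ we have $M=d^n$, so large systems can only be learned under a structural assumption. The standard one is that $\psi$ is a matrix product state (MPS) of bond dimension $r$, that is, a tensor train of rank at most $r$. Such states have about $ndr^2$ degrees of freedom, and they approximate the ground states of gapped spin chains \cite{AKLV}. It is natural to ask whether $ndr^2/\varepsilon$ copies suffice, and whether an efficient algorithm achieves this.

Previous work leaves a polynomial gap. The first efficient algorithms \cite{Cramer,LLP} disentangle one site at a time and spend fresh copies on each site. According to the analysis in \cite{Bakshi,LCH}, they use $\widetilde O(n^5r^2/\varepsilon^4)$ copies for fixed $d$. Lin, Chia and Hung \cite{LCH} ask how far the gap to the lower bound can be narrowed. They obtain $\widetilde O(n^3d^4r^6/\varepsilon^4)$ copies, also for periodic boundary conditions, together with the lower bound $\Omega(nd/\varepsilon)$. Caro, McHugh and Strelchuk \cite{CMS} treat general trees. For a chain, and in terms of infidelity, their bound is $\widetilde O(n^3d^2r^2/\varepsilon^2)$. A quadratic dependence on $n$ is obtained in \cite{Sketch} from random Pauli measurements, but nonadaptive single-qubit measurements cannot learn all MPS efficiently if learning parity with noise is hard \cite{LCH}. Covering arguments give further bounds \cite{Qin}, including nearly linear ones by hypothesis selection as in \cite{Zhao}, but no polynomial time algorithm. Agnostic versions of the problem are studied in \cite{Bakshi,LCH,CMS,CC}.

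Our starting point is the work of Rauhut, Schneider and Stojanac \cite{RSS} on the recovery of tensors from linear measurements. They replace the intractable projection onto low rank tensors by successive truncations of matricizations \cite{Grasedyck,Oseledets}. They also use the orthogonalized tree representation to add up costs node by node, so that the number of measurements is governed by the degrees of freedom, and one set of measurements serves all steps. We carry this plan over to tomography. The obstacle is that a measurement disturbs the copies, and an estimate of the leading singular subspace at one node would ordinarily use them up.

We overcome this by a randomized truncation. Suppose that the steps performed so far have left a space $W$ of dimension $M$ at the current node. For a subspace $U\subset W$ of dimension $r$, let $A_U=I-\frac12(P_W-P_U)$, which damps the directions that $U$ would discard. We select $U$ by the measurement with Kraus operators
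\[
K(U)=\big(A_U^{1/2}\big)^{\otimes N}\big(\E_{U'}A_{U'}^{\otimes N}\big)^{-1/2},
\]
where $U'$ is uniformly distributed, and we pass the same $N$ copies on to the next node. After one sweep through the tree, the selected subspaces determine a state $\phi$ of the prescribed ranks. We prove that for every input state $\rho$,
\[
\E\big[1-\ip{\phi,\rho\phi}\big]\le\frac{4\Delta}{N+1}+4\tau(\rho),
\]
see Theorem~\ref{thm:main}. Here $\Delta$ is the number of degrees of freedom of the format, and $\tau(\rho)$ is the sum of the spectral tails at all nodes, which vanishes for a state of the prescribed ranks.

The second contribution is an implementation of the sweep in polynomial time (Theorem~\ref{thm:time}). The third is a matching lower bound (Theorem~\ref{thm:lower}). Together they show that the optimal number of copies is
\begin{align*}
&\Theta\big(ndr^2/\varepsilon\big)&&\text{for MPS with } n\ge3\lceil\log_dr\rceil,\\
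&\Theta\big((ndr+nr^3)/\varepsilon\big)&&\text{for the hierarchical Tucker format with } r\le d,\\
&\Theta\big((ndr+r^n)/\varepsilon\big)&&\text{for the Tucker format with } r\le d,
\end{align*}
and that it is attained in time polynomial in this number. For accuracy $\varepsilon$ in trace distance, replace $\varepsilon$ by $\varepsilon^2$.

Several of our ingredients are borrowed. The normalization of $K(U)$ is that of the pretty good measurement \cite{HW}, which was applied to tomography in \cite{Haah}. The damping resembles the exponential mechanism \cite{MT}, and privacy was linked to gentle measurement in \cite{AR}. One batch of copies is shared among many rank tests in \cite{SW,LL,Cohen}. Our analysis combines a leave-one-out argument, in the spirit of \cite{BE}, with a variant of the quantum union bound \cite{Gao,OV}. Further sources are named where they are used.

Section~\ref{sec:formats} recalls the tensor formats. Section~\ref{sec:sweep} defines the sweep and bounds its error, Section~\ref{sec:time} gives the implementation, and Section~\ref{sec:lower} contains the lower bounds.

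\subsection{Notation}

All spaces are complex. We write $\norm{\cdot}$ for the Euclidean norm and the operator norm, $P_U$ for the orthogonal projector onto $U$, and $[k]=\{1,\dots,k\}$. Operators on some factors of a tensor product are extended by the identity, and $X^{(i)}$ denotes $X$ acting on the $i$-th copy. For a unit vector $\phi$ and a density matrix $\rho$ we put
\[
\err(\phi,\rho)=1-\ip{\phi,\rho\phi}.
\]
The trace distance is $\frac12\norm{\rho-\sigma}_1$. For pure states it is at most the Euclidean distance of the vectors.

An \emph{instrument} is a family of Kraus operators $K(\omega)$, indexed by a probability space, with $\E K(\omega)^*K(\omega)=I$. On the state $X$, its outcome has density $\tr(K(\omega)XK(\omega)^*)$, and the unnormalized state after the measurement is $K(\omega)XK(\omega)^*$. The \emph{isometry of the instrument} maps a vector $x$ to the square integrable function $\omega\mapsto K(\omega)x$.

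We use the following standard facts \cite{FH}. By Schur--Weyl duality,
\[
(\C^M)^{\otimes k}=\bigoplus_\lambda\cV_\lambda\otimes\mathcal P_\lambda ,
\]
where $\lambda$ runs over the partitions of $k$ with at most $M$ parts. The $\cV_\lambda$ and the $\mathcal P_\lambda$ are pairwise inequivalent irreducible representations of $U(M)$ and of the symmetric group, respectively. The projector $\Pi_\lambda$ onto a summand is a linear combination of permutations of the factors. It commutes with all permutations and with every operator that commutes with the action of $U(M)$. An operator commuting with both groups is scalar on each summand. The representation $\cV_\lambda$ has highest weight $\lambda$, and its character is the Schur polynomial $s_\lambda$. If $\mathcal P_\mu$ occurs in the restriction of $\mathcal P_\lambda$ to a smaller symmetric group, then $\mu_i\le\lambda_i$ for all $i$ (the branching rule).

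\section{Tree tensor networks and tensor rank}\label{sec:formats}

Fix a rooted tree with $m$ nodes and root $o$. Each node $v$ carries a space $\C^{d_v}$, where $d_v=1$ is allowed. Let $\cH_v$ be the tensor product of the spaces at $v$ and at its descendants, and let $\cH=\cH_o$. The \emph{rank at $v$} of a vector in $\cH$ is the rank of its matricization with respect to $\cH_v$ and the remaining factors. A \emph{rank tuple} $\rr=(r_v)$ consists of integers with $r_o=1$ and
\[
1\le r_v\le M_v:=d_v\prod_{c\text{ child of }v}r_c .
\]
We denote by $\cS_\rr$ the set of unit vectors of rank at most $r_v$ at every $v$.

A \emph{nested family} is a family of subspaces with
\[
U_v\subset W_v:=\C^{d_v}\otimes\bigotimes_{c\text{ child of }v}U_c\subset\cH_v,\qquad\dim U_v=r_v .
\]
A unit vector $\phi$ spanning $U_o$ then belongs to $\cS_\rr$. Conversely, the column spaces of the matricizations of a nonzero vector form a nested family for its exact ranks. The subspace $U_v$ ranges over a Grassmannian of dimension $r_v(M_v-r_v)$, so the number of degrees of freedom of a nested family is
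\[
\Delta=\Delta(\rr):=\sum_vr_v(M_v-r_v).
\]

A nested family is stored through isometries $B_v:\C^{r_v}\to\C^{M_v}$. They define the frames $F_v=(I_{d_v}\otimes\bigotimes_cF_c)B_v$ with range $U_v$, and the unit vector $\phi(B)=F_o$. All frames are isometries. Exchanging one factor at a time, as in the covering estimates of \cite{RSS}, therefore gives
\begin{equation}\label{eq:telescope}
\norm{\phi(B)-\phi(B')}\le\sum_v\norm{B_v-B'_v}.
\end{equation}

The projectors $D_v=P_{W_v}-P_{U_v}$ describe what is discarded at each node. They commute. Indeed, $D_uD_v=0$ if $u$ is a proper descendant of $v$, and projectors from disjoint subtrees act on different factors. By induction from the leaves, a vector annihilated by all $D_v$ is fixed by all $P_{U_v}$, and hence is a multiple of $\phi$. Consequently,
\begin{equation}\label{eq:product}
\prod_v\big(I-\tfrac12D_v\big)\le\tfrac12(I+\phi\phi^*).
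\end{equation}

Three formats on $n$ sites of dimension $d\ge2$ are of particular interest.
\begin{itemize}
\item \textbf{MPS, or tensor trains.} The tree is the path $1,\dots,n$ with root $n$, with $d_i=d$ and $r_i=\min\{r,d^i,d^{n-i}\}$. Then $\cS_\rr$ consists of all open boundary MPS of bond dimension at most $r$, and $\Delta\le ndr^2$.
\item \textbf{Hierarchical Tucker (HT).} The tree has $n\ge3$ leaves with $d_v=d$. Every other node has two children and $d_v=1$. We take $r_v=r\le d$ for $v\ne o$. Then $\Delta=nr(d-r)+(n-2)r^2(r-1)+r^2-1$.
\item \textbf{Tucker.} The root has $d_o=1$ and $n\ge2$ children, which are leaves with $d_v=d$ and $r_v=r\le d$. Then $\Delta=nr(d-r)+r^n-1$.
\end{itemize}

For a density matrix $\rho$ on $\cH$, let $\tau_v(\rho)$ be the sum of all but the $r_v$ largest eigenvalues of its reduced state on $\cH_v$, and put $\tau(\rho)=\sum_v\tau_v(\rho)$. For a pure state, this is the usual bound on the squared error of truncation by successive SVDs \cite{Grasedyck,Oseledets}. Every $\phi\in\cS_\rr$ satisfies $\phi\phi^*\le Q$ for some projector $Q$ of rank at most $r_v$ on $\cH_v$. Hence $\tau_v(\rho)\le\err(\phi,\rho)$, and
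\begin{equation}\label{eq:quasi}
\tau(\rho)\le m\min_{\phi\in\cS_\rr}\err(\phi,\rho).
\end{equation}

\section{Analysis of the thresholding sweep}\label{sec:sweep}

We first define the measurement that takes the place of one truncated SVD.

\begin{definition}[Randomized thresholding]\label{def:instrument}
Let $W$ be an $M$-dimensional subspace of a finite dimensional Hilbert space $\cK$, and let $1\le r\le M$. For a uniformly distributed $r$-dimensional subspace $U\subset W$, put
\[
D=P_W-P_U,\qquad A=I-\tfrac12D,\qquad R_k=\E A^{\otimes k},\qquad K_k(U)=(A^{1/2})^{\otimes k}R_k^{-1/2}.
\]
The instrument $K_k$ on $\cK^{\otimes k}$ is called \emph{rank-$r$ thresholding in $W$}.
\end{definition}

Since $2^{-k}I\le R_k\le I$, the inverse exists, and $\E K_k^*K_k=I$ by construction. Each $K_k(U)$ commutes with all permutations of the $k$ factors.

The \emph{thresholding sweep} receives $\rho^{\otimes N}$ and visits the nodes in a fixed order $v_1,\dots,v_m$ in which children precede their parents. At the node $v$, the space $W_v$ is determined by the earlier outcomes. The sweep applies rank-$r_v$ thresholding in $W_v$ to the $N$ copies of $\cH_v$ and calls the outcome $U_v$. At the end it returns a unit vector $\phi\in U_o$.

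\begin{theorem}\label{thm:main}
For every tree, every rank tuple $\rr$, every density matrix $\rho$ on $\cH$ and every $N$, the output $\phi\in\cS_\rr$ of the thresholding sweep satisfies
\[
\E\err(\phi,\rho)\le\frac{4\Delta}{N+1}+4\tau(\rho).
\]
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(a)] No spectral gap or injectivity is assumed, and the true ranks may be smaller than $\rr$. The proof never compares $U_v$ with a singular subspace of the input.
\item[(b)] By \eqref{eq:quasi}, the second term is at most $4m$ times the least possible error. This is quasi-optimality as in \cite{RSS}. It is weaker than the additive guarantee of the proper agnostic learner of \cite{CC}, whose running time is exponential in the bond dimension.
\item[(c)] The measurements are collective. We make no claim about the optimal number of copies for single-copy measurements.
\end{itemize}
\end{remark}

The proof requires two lemmas. In the setting of Definition~\ref{def:instrument}, write
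\[
q=r(M-r),\qquad\theta(\lambda)=\sum_{i>r}\lambda_i .
\]
The first lemma says that on $\cV_\lambda$, thresholding leaves on average at most $\theta(\lambda)+q$ copies outside $U$, however many copies there are. The counting device in its proof goes back to Macaulay \cite{Macaulay}.

\begin{lemma}\label{lem:count}
Let $U\subset\C^M$ have dimension $r$, and consider the action of $\mathcal N=\sum_{i=1}^k(I-P_U)^{(i)}$ on $\cV_\lambda$. Its eigenvalues are of the form $\theta(\lambda)+j$ with integers $j\ge0$, and their multiplicities $h_j$ satisfy
\[
\sum_jj\,2^{-j}h_j\le q\sum_j2^{-j}h_j .
\]
\end{lemma}

\begin{proof}
Choose an orthonormal basis whose first $r$ vectors span $U$, and let $e_{ab}$ denote the action of the matrix units of $\mathfrak{gl}_M$. Then $\mathcal N=\sum_{a>r}e_{aa}$ has eigenvalue $\theta(\lambda)$ on the highest weight vector. Let $X_1,\dots,X_q$ be the operators $e_{ab}$ with $a>r\ge b$. They commute with each other and raise the eigenvalue of $\mathcal N$ by one. All other $e_{ab}$ with $a>b$ commute with $\mathcal N$.

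By the Poincar\'e--Birkhoff--Witt theorem, $\cV_\lambda$ is spanned by ordered monomials in the $e_{ab}$, $a>b$, applied to the highest weight vector, and we may place the $X_i$ on the left. This proves the claim on the eigenvalues. It also shows the following. If $y_1,\dots,y_{h_0}$ is a basis of the lowest eigenspace, then the eigenspace for $\theta(\lambda)+j$ is spanned by the vectors $X^\alpha y_l$, where $\alpha$ is a multi-index with $|\alpha|=j$.

Order the pairs $(l,\alpha)$ of each degree $|\alpha|$ lexicographically. Call a pair \emph{standard} if $X^\alpha y_l$ is not in the span of the vectors given by earlier pairs of that degree. There are $h_j$ standard pairs of degree $j$. Multiplication by $X_i$ preserves the order. So if $(l,\alpha)$ is standard and $\alpha_i\ge1$, then lowering $\alpha_i$ by one gives a standard pair. Summing over standard pairs, we obtain
\[
(j+1)h_{j+1}=\sum_{(l,\alpha):\,|\alpha|=j+1}\ \sum_{i=1}^q\alpha_i\le\sum_{(l,\beta):\,|\beta|=j}\ \sum_{i=1}^q(\beta_i+1)=(j+q)h_j .
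\]
Thus $\sum_jj2^{-j}h_j\le\frac12\sum_j(j+q)2^{-j}h_j$, which is the assertion.
\end{proof}

The second lemma compares thresholding on $k$ copies with thresholding on $k-1$ copies. On $\cK^{\otimes k}$, let $R_k^{\setminus i}$ be the operator $R_{k-1}$ acting on all factors except the $i$-th, and put
\begin{equation}\label{eq:G}
G_i=R_k^{1/2}\big(R_k^{\setminus i}\big)^{-1/2},\qquad\Theta=\sum_\lambda\theta(\lambda)\Pi_\lambda .
\end{equation}
Here $\Pi_\lambda$ refers to the whole space $\cK^{\otimes k}$. In particular, $\Theta$ does not depend on $W$.

\begin{lemma}\label{lem:one}
For $k\ge1$ the following statements hold.
\begin{itemize}
\item[(a)] The operators $R_k$ and $R_k^{\setminus i}$ commute, and $2^{-1/2}I\le G_i\le I$.
\item[(b)] $K_{k-1}(U)\otimes A^{1/2}=K_k(U)G_k$ for every $U$.
\item[(c)] $\sum_{i=1}^k(I-G_i)\le\frac12(qI+\Theta)$.
\item[(d)] $\Theta\le\sum_{i=1}^k(I-Q)^{(i)}$ for every rank-$r$ projector $Q$ on $\cK$.
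\end{itemize}
\end{lemma}

\begin{proof}
Decompose $\cK^{\otimes k}$ into the blocks $W^{\otimes S}\otimes(W^\perp)^{\otimes[k]\setminus S}$ with $S\subset[k]$. The operator $A$ preserves $W$ and is the identity on $W^\perp$. So $R_k$ and $R_k^{\setminus i}$ preserve each block and act there only on $W^{\otimes S}$. Both commute with the diagonal action of the unitary group of $W$, and $R_k$ also commutes with the permutations of $S$. Thus $R_k$ is scalar on each Schur--Weyl summand of $W^{\otimes S}$, and $R_k^{\setminus i}$ preserves these summands. Together with $\frac12R_k^{\setminus i}\le R_k\le R_k^{\setminus i}$, this gives (a). Part (b) is immediate from the definitions. Part (d) is the first claim of Lemma~\ref{lem:count}, applied with $\cK$ in place of $\C^M$.

For (c), we use $1-g\le\frac12(g^{-2}-1)$ for $g>0$, and $I-A=AD$. These give
\begin{equation}\label{eq:ratio}
2\sum_i(I-G_i)\le R_k^{-1}\sum_i\big(R_k^{\setminus i}-R_k\big)=R_k^{-1}\,\E\Big[A^{\otimes k}\sum_iD^{(i)}\Big].
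\end{equation}
Note that $A^{\otimes k}=2^{-\sum_iD^{(i)}}$. Consider the summand of the block $S$ that belongs to a partition $\mu$ of $|S|$. Both factors on the right of \eqref{eq:ratio} are scalar there. We compute the scalars by taking traces over $\cV_\mu$. By Lemma~\ref{lem:count}, their product is
\[
\frac{\sum_j(\theta(\mu)+j)2^{-j}h_j}{\sum_j2^{-j}h_j}\le\theta(\mu)+q .
\]
Let $Y_\mu$ be the sum of these summands over all $S$ with $|S|=|\mu|$. The spaces $Y_\mu$ decompose $\cK^{\otimes k}$ orthogonally. They are invariant under all permutations of $[k]$, and hence under each $\Pi_\lambda$. If $\Pi_\lambda$ does not vanish on $Y_\mu$, then it does not vanish on the $\mu$-summand of some block $S$. Since $\Pi_\lambda$ commutes with the permutations of $S$, the representation $\mathcal P_\mu$ then occurs in the restriction of $\mathcal P_\lambda$, so that $\theta(\mu)\le\theta(\lambda)$. Therefore $\Theta\ge\theta(\mu)$ on $Y_\mu$, and (c) follows.
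\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\psi$ be a purification of $\rho$, and put $k=N+1$. We compare two processes on $\psi^{\otimes k}$. The first is the sweep on all $k$ copies. The second is the sweep on $N$ copies, during which the last copy is only damped.

As a reference measure on the outcomes, we take each $U_{v_j}$ uniformly distributed in $W_{v_j}$, given the earlier subspaces. Vectors with index $j$ below are functions of the first $j$ outcomes, and norms and inner products include integration with respect to this measure. Let $A_j$, $K_{j,N}$ and $K_{j,k}$ be the operators of Definition~\ref{def:instrument} at $v_j$. Let $G_{j,i}$ and $\Theta_j$ be the corresponding operators \eqref{eq:G} on $k$ copies. Note that $G_{j,i}$ depends only on the first $j-1$ outcomes. Write $T_j$ for the isometry of $K_{j,k}$. Starting from $\Psi_0=x_0=\psi^{\otimes k}$, we define
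\[
\Psi_j=T_j\Psi_{j-1},\qquad x_j=\big(K_{j,N}\otimes A_j^{1/2}\big)x_{j-1}=T_jG_{j,k}\,x_{j-1},
\]
where the last equality is Lemma~\ref{lem:one}(b). The $\Psi_j$ are unit vectors. Moreover,
\[
x_m=\big(K_{m,N}\cdots K_{1,N}\psi^{\otimes N}\big)\otimes\big(A_m^{1/2}\cdots A_1^{1/2}\psi\big).
\]
For fixed outcomes, the squared norm of the first factor is their density under the actual sweep. With $b=\norm{x_m}\le1$, inequality \eqref{eq:product} therefore gives
\begin{equation}\label{eq:b}
b^2=\E\tr\Big(\rho\prod_jA_j\Big)\le1-\tfrac12\E\err(\phi,\rho),
\end{equation}
where the expectations refer to the sweep on $N$ copies.

Next we estimate $\eta_j=\ip{\Psi_{j-1},(I-G_{j,k})\Psi_{j-1}}$. For every value of the outcomes, $\Psi_{j-1}$ is invariant under permutations of the $k$ copies. So $\eta_j$ does not change if $G_{j,k}$ is replaced by $G_{j,i}$. With $v=v_j$, Lemma~\ref{lem:one}(c) yields
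\[
\eta_j\le\frac{r_v(M_v-r_v)+\ip{\Psi_{j-1},\Theta_j\Psi_{j-1}}}{2k}.
\]
The operator $\Theta_j$ is a fixed linear combination of permutations of the $k$ copies of $\cH_v$. An earlier node $u$ is either a descendant of $v$, or its subtree is disjoint from that of $v$. In the first case, a permutation of the copies of $\cH_v$ is the tensor product of the same permutation of the copies of $\cH_u$ with an operator on the other factors. In both cases it commutes with the Kraus operators at $u$. Hence, by Lemma~\ref{lem:one}(d) with $Q$ the projector onto $r_v$ leading eigenvectors of the reduced state of $\rho$,
\[
\ip{\Psi_{j-1},\Theta_j\Psi_{j-1}}=\ip{\Psi_0,\Theta_j\Psi_0}\le k\,\tau_v(\rho).
\]
Summing over the nodes, we obtain
\begin{equation}\label{eq:eta}
\eta:=\sum_j\eta_j\le\frac12\Big(\frac{\Delta}{N+1}+\tau(\rho)\Big).
\end{equation}

It remains to relate $b$ to $\eta$. Since $T_j$ is an isometry, $\ip{\Psi_j,x_j}=\ip{\Psi_{j-1},G_{j,k}x_{j-1}}$. Since $0\le I-G_{j,k}\le I-G_{j,k}^2$, we also have
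\[
\ip{x_{j-1},(I-G_{j,k})x_{j-1}}\le\norm{x_{j-1}}^2-\norm{x_j}^2 .
\]
Two telescoping sums and the Cauchy--Schwarz inequality now give
\begin{align*}
1-b\le|1-\ip{\Psi_m,x_m}|&\le\sum_j\big|\ip{\Psi_{j-1},(I-G_{j,k})x_{j-1}}\big|\\
&\le\sum_j\sqrt{\eta_j}\,\sqrt{\norm{x_{j-1}}^2-\norm{x_j}^2}\le\sqrt{\eta(1-b^2)} .
\end{align*}
Thus $1-b\le\eta(1+b)$, and so $1-b^2\le4\eta$. By \eqref{eq:b}, $\E\err(\phi,\rho)\le8\eta$, and \eqref{eq:eta} completes the proof.
\end{proof}

\section{Polynomial time implementation}\label{sec:time}

Randomized thresholding has a continuum of outcomes, and $R_k$ can be exponentially ill-conditioned. We now show that the sweep can nevertheless be carried out by a small circuit. Running time counts elementary quantum gates and classical operations.

\begin{theorem}\label{thm:time}
There is a quantum algorithm which, given the tree, $\rr$, a number $\gamma\in(0,1)$ and $N$ copies of an arbitrary state $\rho$, runs in time polynomial in $N$, $m$, $\max_vM_v$ and $1/\gamma$, and outputs isometries $\widehat B_v$ such that $\phi(\widehat B)\in\cS_\rr$ satisfies
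\[
\E\err(\phi(\widehat B),\rho)\le\frac{4\Delta}{N+1}+4\tau(\rho)+\gamma .
\]
\end{theorem}

\begin{corollary}\label{cor:prob}
Let $\varepsilon,\delta\in(0,1)$. From $O(\Delta\varepsilon^{-1}\log(2/\delta))$ copies of $\rho$, and in time polynomial in $m$, $\max_vM_v$, $1/\varepsilon$ and $\log(2/\delta)$, one can compute $\phi\in\cS_\rr$ such that $\err(\phi,\rho)\le\varepsilon+144\,\tau(\rho)$ with probability at least $1-\delta$.
\end{corollary}

\begin{remark}
\begin{itemize}
\item[(a)] A periodic MPS of bond dimension $r$ is an open boundary MPS of bond dimension $r^2$. In this form it is learned from $O(ndr^4/\varepsilon)$ copies.
\item[(b)] Consider a chain with bounded nearest neighbor interactions, fixed local dimension, a unique ground state and a constant spectral gap. By \cite{AKLV}, the ground state is approximated to any fixed inverse polynomial accuracy by an MPS of bond dimension $\exp(\widetilde O(\log^{3/4}n))$. By \eqref{eq:quasi} and Corollary~\ref{cor:prob}, it can be learned to any fixed accuracy from $n^{1+o(1)}$ copies in polynomial time, without knowledge of the Hamiltonian.
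\end{itemize}
\end{remark}

In the next two lemmas we take $\cK=W=\C^M$. Thus $A=\frac12(I+P)$ with $P=P_U$, and $a:=\tr A=(M+r)/2$ lies in $[M/2,M]$. The idea is to enlarge the batch by artificial copies, from which $P$ can be read off by ordinary tomography. With $G_k$ as in \eqref{eq:G} on $k$ copies, define the map
\[
\mathcal C_k(X)=a^{-1}G_k(X\otimes I)G_k
\]
from $k-1$ to $k$ copies. It is the Petz recovery map \cite{Petz} of the partial trace with respect to $R_k$, and an analogue of Werner's cloning map \cite{Werner}. That cloning turns into estimation in the limit is a known principle \cite{BA}. We need a quantitative form that also controls the state of the original copies.

\begin{lemma}\label{lem:circuit}
The map $\mathcal C_k$ is a channel. It can be implemented to error $\xi$ in diamond norm in time polynomial in $k$, $M$ and $1/\xi$.
\end{lemma}

\begin{proof}
The partial trace of $R_k$ over the last factor is $aR_{k-1}$. So that of $G_k^2$ is $aI$, and $\mathcal C_k$ preserves the trace. We have $R_k=\sum_\lambda f(\lambda)\Pi_\lambda$ with
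\[
f(\lambda)=s_\lambda\big(\underbrace{1,\dots,1}_{r},\underbrace{\tfrac12,\dots,\tfrac12}_{M-r}\big)\big/s_\lambda\big(\underbrace{1,\dots,1}_{M}\big).
\]
These rational numbers are computable in polynomial time by the Jacobi--Trudi determinant. On the joint range of the commuting projectors $\Pi_\lambda$ and $\Pi_\mu\otimes I$, the operator $G_k$ equals $\sqrt{f(\lambda)/f(\mu)}\le1$.

The Schur transform, which realizes the Schur--Weyl decomposition with the partition in a separate register, has circuits of accuracy $\xi$ and size polynomial in $k$, $M$ and $\log(1/\xi)$ \cite{BCH}. We use it to build a unitary $\mathsf W$ as follows. Prepare a maximally entangled vector $\Omega$ on the new copy and an environment. Compute $\lambda$ and $\mu$ into ancillas, each by a Schur transform, a copy of the label and the inverse transform. Rotate a flag qubit so that its state $0$ has amplitude $\frac12\sqrt{M/a}\sqrt{f(\lambda)/f(\mu)}\le1$. Then uncompute the labels. On input $x$, the component with flag $0$ is $\frac12Vx$, where
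\[
Vx=\sqrt{M/a}\,(G_k\otimes I)(x\otimes\Omega)
\]
is an isometric dilation of $\mathcal C_k$.

One round of oblivious amplitude amplification \cite{Berry} removes the factor $\frac12$. Let $\Pi$ project onto the states with initialized ancillas, let $\Pi'$ project onto flag $0$, and put $Y=\Pi'\mathsf W\Pi=\frac12V$. Then
\[
\Pi'\mathsf W(2\Pi-I)\mathsf W^*(2\Pi'-I)\mathsf W\Pi=4YY^*Y-3Y=-V .
\]
Since $V$ is an isometry, the leading $\Pi'$ can be omitted. Discarding the environment gives $\mathcal C_k$.
\end{proof}

\begin{lemma}\label{lem:clone}
Let $0\le k<\ell$ and $\xi\in(0,1)$. Put $\zeta=\xi/(2\ell M^3)$, and let
\[
L\ge\ell+2\zeta^{-2}\log\big(8(2M)^k\zeta^{-2}\big).
\]
Let $X$ be any state on $(\C^M)^{\otimes k}$ and a reference system. Apply $\mathcal C_{k+1},\dots,\mathcal C_L$ and discard the last $L-\ell$ copies. The result is within trace distance $\xi$ of
\begin{equation}\label{eq:ideal}
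\E\Big[K_k(U)XK_k(U)^*\otimes(A/a)^{\otimes(\ell-k)}\Big].
\end{equation}
\end{lemma}

\begin{proof}
The product of the operators $G_j$ telescopes, so the state on $L$ copies and the reference is
\[
Z=a^{k-L}R_L^{1/2}\big(R_k^{-1/2}XR_k^{-1/2}\otimes I\big)R_L^{1/2}.
\]
Let $z$ purify $Z$. In this proof, $T_j$ denotes the isometry of thresholding on the \emph{last} $j$ copies. We have
\[
K_L(U)ZK_L(U)^*=K_k(U)XK_k(U)^*\otimes(A/a)^{\otimes(L-k)} .
\]
So the reduced state of $T_Lz$ on the first $\ell$ copies and the reference is \eqref{eq:ideal}. The reduced state of $T_{L-\ell}z$ on these systems is that of $z$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
\norm{(T_j-T_{j-1})z}\le\xi/\ell\qquad\text{for }L-\ell<j\le L .
\end{equation}

Fix such a $j$, number the last $j$ copies $0,\dots,j-1$, and write $T=T_j$ and $T'=T_{j-1}$. Let $G$ be the operator \eqref{eq:G} on these copies with copy $0$ left out, and let $A_0$ act on functions of $U$ by pointwise multiplication with $A^{(0)}$. By Lemma~\ref{lem:one}(b),
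\[
A_0^{1/2}T'=TG,\qquad\text{and hence}\qquad T'^*A_0T'=G^2 .
\]
The spectrum of $A$ lies in $\{\frac12,1\}$, so $A^{1/2}=(2-\sqrt2)A+(\sqrt2-1)I$. It follows that the contraction
\[
C:=T^*T'=G^{-1}T'^*A_0^{1/2}T'=(2-\sqrt2)G+(\sqrt2-1)G^{-1}
\]
is positive and commutes with $G$. As $G\le I$, we have $I-C\le G^{-1}(I-C^2)G^{-1}$. Therefore
\[
\norm{(T-T')z}^2=2\ip{z,(I-C)z}\le2\norm{(I-TT^*)T'G^{-1}z}^2=2\big\|(I-TT^*)A_0^{-1/2}Tz\big\|^2 .
\]
Let $J$ be the average of the $j-1$ operators that swap copy $0$ with a copy $i\in[j-1]$. Then $JT=TJ$, so $(I-TT^*)JT=0$. Moreover, $A^{-1/2}$ is an affine function of $A$ whose slope has modulus $2(\sqrt2-1)<1$. Since $a\le M$, we conclude that
\begin{equation}\label{eq:J}
\norm{(T-T')z}\le\sqrt2\,M\norm{(J-A_0/a)Tz}.
\end{equation}

Let $H_1,\dots,H_{M^2}$ be a Frobenius orthonormal basis of the Hermitian matrices. Then $\norm{H_p}\le1$, and the swap equals $\sum_pH_p\otimes H_p$. Thus
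\[
J-A_0/a=\sum_pH_p^{(0)}Y_p,\qquad Y_p=\frac1{j-1}\sum_{i=1}^{j-1}H_p^{(i)}-\frac{\tr(H_pA)}{a}\,I,\qquad\norm{Y_p}\le2 .
\]
The reduced state of $X$ on the $k$ copies is at most $I$, and $R_k^{-1}\le2^kI$. So the reduced state of $z$ on the $L$ copies is at most $(2M)^ka^{-L}R_L$, and that on the last $j$ copies is at most $(2M)^ka^{-j}R_j$. Conjugation by $K_j(U)$ maps $a^{-j}R_j$ to the product state $(A/a)^{\otimes j}$. In this product state, the observable $Y_p$ is a centered average of $j-1\ge L-\ell$ independent variables with values in $[-1,1]$. Hoeffding's inequality and the choice of $L$ give
\[
\norm{Y_pTz}^2\le\zeta^2+4(2M)^k\cdot2e^{-(L-\ell)\zeta^2/2}\le2\zeta^2 .
\]
Inserting this into \eqref{eq:J} yields $\norm{(T-T')z}\le2M^3\zeta=\xi/\ell$, which is \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
We first reduce each step to registers of dimension $M_v$. After the step at $v$, measure on each copy whether it lies in $U_v$. These projectors commute with all later Kraus operators and all later measurements of this kind, so the law of the subspaces is unchanged. Call a copy \emph{active} at $v$ if it was found in $U_c$ for every child $c$ of $v$. Active copies lie in $W_v$ and the others lie in $W_v^\perp$. By the block structure in the proof of Lemma~\ref{lem:one}, the step at $v$ acts as thresholding with $\cK=W_v$ on the $k\le N$ active copies, and as the identity on the others. A copy found outside $U_v$ is inactive at all ancestors of $v$, so its part in $\cH_v$ can be discarded. For a copy found in $U_v$, we store this part in $\C^{r_v}$.

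Put $\xi=\gamma/(6m(N+2))$, and write $M=M_v$ and $r=r_v$. In these coordinates, consider the following \emph{ideal step}.
\begin{enumerate}
\item Apply thresholding to the $k$ active copies of $\C^M$, with outcome $P$. Append $t$ copies of $A/a$.
\item Measure the $H_p$ on the appended copies, and estimate each $\tr(H_pA)/a$ to accuracy $\xi/(8M^2)$. By Hoeffding's inequality, $t=O(M^6\xi^{-2}\log(M/\xi))$ copies suffice for total failure probability $\xi$. Let $\widehat A$ be the resulting estimate of $A$. Let $\widehat B$ be an isometry onto $r$ leading eigenvectors of $\widehat A$, and put $\widehat P=\widehat B\widehat B^*$.
\item If $\|\widehat P-P\|\le\xi$, let $B$ be the isometric polar factor of $P\widehat B$. Otherwise let $B$ be any isometry with $BB^*=P$, chosen measurably.
\item Apply the isometry $x\mapsto B^*x\oplus(I-BB^*)x$ to each active copy. Measure which summand it lies in, and keep it only in the first case.
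\end{enumerate}
In both cases of item 3 we have $BB^*=P$. The additional randomness only selects a basis of the subspace, so the ideal steps produce a vector $\phi(B)$ with the law in Theorem~\ref{thm:main}, up to a phase. If the estimation succeeds, then $\|2\widehat A-I-P\|\le\xi/4$, and Weyl's inequality gives $\|\widehat P-P\|\le\xi/2$. Whenever $\|\widehat P-P\|\le\xi$, we have $\|P\widehat B-\widehat B\|\le\xi$, and the singular values of $P\widehat B$ lie in $[1-\xi,1]$. Hence $\|B-\widehat B\|\le2\xi$. By \eqref{eq:telescope} and a union bound, the ideal process satisfies
\begin{equation}\label{eq:idealerr}
\E\err(\phi(\widehat B),\rho)\le\E\err(\phi(B),\rho)+3m\xi .
\end{equation}

The \emph{actual step} replaces item 1 by the procedure of Lemma~\ref{lem:clone} with $\ell=k+t$, implemented by Lemma~\ref{lem:circuit} with total error $\xi$. It omits item 3 and uses $\widehat B$ in item 4. The number $L$ can be taken polynomial in $N$, $M$ and $1/\xi$, so this step runs in polynomial time.

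Regard both steps as channels that output $\widehat B$, the set of kept copies and the remaining registers. In coordinates, later ideal steps do not refer to the earlier $P$ or $B$, so both processes are compositions of such channels. On any input, replacing item 1 changes the output by at most $2\xi$ in trace distance. Except with probability $\xi$, the two versions of the isometry in item 4 differ by at most $3\xi$ in norm, so replacing $B$ by $\widehat B$ costs at most $\xi+3N\xi$. Summing over the nodes, the laws of $(\widehat B_v)_v$ in the two processes differ by at most $3m(N+1)\xi$ in total variation.

Together with \eqref{eq:idealerr}, the expected error exceeds the bound of Theorem~\ref{thm:main} by at most $3m(N+2)\xi=\gamma/2$. The measurements in item 2, the isometries in item 4 and the classical linear algebra involve only spaces of dimension $O(M)$. They can be carried out in polynomial time with a total rounding error of at most $\gamma/2$.
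\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:prob}]
Apply Theorem~\ref{thm:time} with $N=\lfloor288\Delta/\varepsilon\rfloor$ and $\gamma=\varepsilon/72$. The expected error is at most $e_0=4\tau(\rho)+\varepsilon/36$. Call an output good if its error is at most $4e_0$, which has probability at least $3/4$. Among $O(\log(2/\delta))$ independent runs, more than half are good with probability at least $1-\delta$.

We use the distance $\norm{\phi\phi^*-\phi'\phi'^*}=(1-|\ip{\phi,\phi'}|^2)^{1/2}$, which is computable in polynomial time by contracting the two networks from the leaves. The function $\err(\phi,\rho)^{1/2}=\|(I-\phi\phi^*)\rho^{1/2}\|_F$ is $1$-Lipschitz for this distance. Moreover, the largest eigenvalue of $\phi\phi^*+\phi'\phi'^*$ is $1+|\ip{\phi,\phi'}|$. So two good outputs satisfy $1-|\ip{\phi,\phi'}|\le8e_0$ and have distance at most $4\sqrt{e_0}$. Return the output that is the center of the smallest ball containing more than half of all outputs. This ball has radius at most $4\sqrt{e_0}$ and contains a good output. Its center therefore has error at most $(4\sqrt{e_0}+2\sqrt{e_0})^2=36e_0$.
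\end{proof}

\section{Lower bounds}\label{sec:lower}

Let $N_*(\varepsilon)$ be the least $N$ for which some measurement on $\psi^{\otimes N}$ returns, for every $\psi\in\cS_\rr$ and with probability at least $2/3$, a density matrix $\sigma$ with $\ip{\psi,\sigma\psi}\ge1-\varepsilon$. There is no restriction on the running time or on the form of $\sigma$.

\begin{theorem}\label{thm:lower}
Let $0<\varepsilon\le1/10$. For the three formats of Section~\ref{sec:formats}, and with universal constants,
\begin{align*}
\text{MPS:}\quad&N_*(\varepsilon)=\Theta\big(ndr^2/\varepsilon\big)\quad\text{provided that }n\ge3\lceil\log_dr\rceil,\\
\text{HT:}\quad&N_*(\varepsilon)=\Theta\big((ndr+nr^3)/\varepsilon\big),\\
\text{Tucker:}\quad&N_*(\varepsilon)=\Theta\big((ndr+r^n)/\varepsilon\big).
\end{align*}
\end{theorem}

Some condition on $n$ is necessary in the first line, because every state is an MPS of bond dimension $d^{\lfloor n/2\rfloor}$. The proof combines two known tools, whose short proofs we include. The first is the moment method for the symmetric subspace \cite{Hayashi,Harrow}.

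\begin{lemma}\label{lem:moment}
Suppose that $\cS_\rr$ contains all products $\psi_1\otimes\dots\otimes\psi_h$ of unit vectors $\psi_i\in L_i$, where the $L_i$ are linear subspaces of dimension $p_i+1$ in the factors of a tensor decomposition of $\cH$. The case $h=1$ is allowed. If $p=\sum_ip_i\ge1$ and $\varepsilon\le1/10$, then $N_*(\varepsilon)\ge p/(16\varepsilon)$.
\end{lemma}

\begin{proof}
The class contains two orthogonal states, so $N=N_*(\varepsilon)\ge1$. Draw the $\psi_i$ independently and uniformly. Then $\E(\psi\psi^*)^{\otimes k}=\Gamma_k/\tr\Gamma_k$, where $\Gamma_k$ projects onto $\bigotimes_i\mathrm{Sym}^k(L_i)$ and $\tr\Gamma_k=\prod_i\binom{k+p_i}{k}$. Let $\mathsf M$ be the measurement. Since $\Gamma_{N+k}\le\Gamma_N\otimes I$,
\[
\tfrac23(1-\varepsilon)^k\le\E\ip{\psi,\sigma\psi}^k=\int\frac{\tr\big[(\mathsf M(d\sigma)\otimes\sigma^{\otimes k})\Gamma_{N+k}\big]}{\tr\Gamma_{N+k}}\le\frac{\tr\Gamma_N}{\tr\Gamma_{N+k}}\le\Big(1+\frac p{N+k}\Big)^{-k}.
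\]
For $k=3N$ this reads
\[
3N\log\Big(1+\frac p{4N}\Big)\le\log\tfrac32-3N\log(1-\varepsilon).
\]
The left side is at least $3\log\frac54\ge\frac32\log\frac32$, so $\log\frac32$ is at most two thirds of it. Hence $1+p/(4N)\le(1-\varepsilon)^{-3}\le1+4\varepsilon$.
\end{proof}

The second tool is that tangent vectors to a fixed rank manifold have at most twice the rank. This is familiar from Riemannian optimization, see \cite{UV,Steinlechner}.

\begin{lemma}\label{lem:tangent}
Suppose that a unit vector $\phi$ has rank exactly $s_v$ at every node $v$. Then $\cH$ has a linear subspace of dimension $\Delta(\mathbf s)+1$ whose elements have rank at most $2s_v$ at every $v$.
\end{lemma}

\begin{proof}
Let $(U_v)$ be the nested family of column spaces of $\phi$. Consider the vectors
\[
c\phi+\sum_vX_v\phi,\qquad c\in\C,
\]
where $X_v$ is an operator on $\cH_v$ with $X_v=D_vX_vP_{U_v}$. The map $X_v\mapsto X_v\phi$ is injective because $U_v$ is the column space of $\phi$ at $v$. We have $P_{U_u}X_u\phi=0$. On the other hand, $P_{U_u}$ fixes $\phi$, and it fixes $X_v\phi$ whenever $v$ is outside the subtree of $u$. For two distinct nodes, at least one is outside the subtree of the other. So the terms are mutually orthogonal, and the dimension is $\Delta(\mathbf s)+1$.

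Now fix $u$. The sum of $c\phi$ and the terms with $v$ outside the subtree of $u$ is fixed by $P_{U_u}$, so it has rank at most $s_u$ at $u$. The sum of the other terms is obtained by applying an operator on $\cH_u$ to $\phi$, so it also has rank at most $s_u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The upper bounds follow from Corollary~\ref{cor:prob}, since $\tau$ vanishes on $\cS_\rr$. For $r=1$, all three classes consist of the product states, and Lemma~\ref{lem:moment} applies with $p=n(d-1)$.

Let $r\ge2$ and $s=\lfloor r/2\rfloor\ge r/3$. For each node $v$, some sum of $s$ product vectors attains the largest possible rank $s_v=\min\{s,\dim\cH_v,\dim\cH/\dim\cH_v\}$. Minors are polynomials in the factors, so a generic sum attains these ranks at all nodes simultaneously. By Lemma~\ref{lem:tangent}, $\cS_\rr$ contains the unit sphere of a subspace of dimension $\Delta(\mathbf s)+1$. Lemma~\ref{lem:moment} gives $N_*(\varepsilon)\ge\Delta(\mathbf s)/(16\varepsilon)$.

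For MPS, put $l=\lceil\log_dr\rceil$. Each node $i$ with $l<i\le n-l$ has $s_{i-1}=s_i=s$. Hence
\[
\Delta(\mathbf s)\ge(n-2l)(d-1)s^2\ge ndr^2/54 .
\]
In the other two formats, the leaves contribute $ns(d-s)\ge ndr/6$ to $\Delta(\mathbf s)$. For HT with $r\le3$ this suffices, because then $r^3\le3dr$. For HT with $r\ge4$, the interior nodes contribute at least $(n-2)s^2(s-1)\ge nr^3/162$. For the Tucker format, $\cS_\rr$ also contains the unit sphere of $(\C^r)^{\otimes n}$, so Lemma~\ref{lem:moment} applies with $p=r^n-1$ as well.
\end{proof}

\end{document}
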